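\documentclass[12pt,reqno]{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}

\title[Mean curvature energies under area constraint]{Subcritical mean curvature energies under area constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ferone, Kawohl and Nitsch \cite{FKN2} found conditions on $f$ under which circles minimize the energy $\int_\gamma f(\kappa)\,ds$ of a plane curve. We study the analogous question for the mean curvature $H$ of closed $n$-dimensional submanifolds of Euclidean space with given area. By the Willmore--Chen inequality, round spheres minimize $\int H^p$ when $p\ge n$. We prove that they are the unique minimizers whenever $p\ge 7/4$, in every dimension $n\ge2$ and every codimension. For hypersurfaces the admissible exponents go down to $1+O(n^{-1}\log n)$. No convexity, embeddedness or topological assumption is needed. We also obtain Michael--Simon inequalities with the optimal coefficient of $H$, and a sufficient and a necessary condition on a general integrand $f(H)$ which merge as $n\to\infty$.
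\end{abstract}

\maketitle

\section{introduction}
Among simple closed plane curves enclosing a given area, circles have the least elastic energy $\int_\gamma\kappa^2$. This is due to Bucur and Henrot \cite{BH} and to Ferone, Kawohl and Nitsch \cite{FKN}. In \cite{FKN2} the latter authors treated energies $\int_\gamma f(\kappa)$, including $f(t)=|t|^p$ for all $p>1$. A central point of these results is that the curves need not be convex.

This paper is concerned with the same question in higher dimension. Let $\Sigma$ be a closed $n$-dimensional submanifold of $\R^{n+m}$ with area $|\Sigma|$. Let $H\ge0$ be the length of its mean curvature vector, normalized so that $H=1$ on the unit sphere $\Sp^n$, and put $\omega_n=|\Sp^n|$. We ask when the round sphere minimizes
\[
E_f(\Sigma):=\int_\Sigma f(H)
\]
among submanifolds of given area. For $f(t)=t^p$ this amounts to the inequality
\begin{equation}\label{isop}
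\int_\Sigma H^p\ge \omega_n^{\frac pn}\,|\Sigma|^{1-\frac pn}.
\end{equation}
We prescribe the area of $\Sigma$ rather than an enclosed volume for two reasons. For $p\le n$, \eqref{isop} and the isoperimetric inequality imply the statement under a volume constraint. For $p>n=2$ that statement is false, even for surfaces bounding a topological ball \cite{FNT}.

By H\"older's inequality, \eqref{isop} becomes stronger as $p$ decreases. The scale invariant case $p=n$ is the Willmore--Chen inequality \cite{Ch}:
\begin{equation}\label{chen}
\int_\Sigma H^n\ge\omega_n,\quad\text{with equality only for round spheres }(n\ge2).
\end{equation}
At the other end, $p=1$, \eqref{isop} is Minkowski's inequality for convex hypersurfaces. It was extended to star-shaped mean convex hypersurfaces by Guan and Li \cite{GL}, and to outward minimizing ones by Huisken, see \cite{AFM}. For a general domain, Agostiniani, Fogagnolo and Mazzieri \cite{AFM} obtained sharp bounds in terms of a capacity or of the area of the minimizing hull, which may be much smaller than $|\Sigma|$. For embedded surfaces in $\R^3$ the case $p=1$, studied in \cite{DHMT}, was settled very recently \cite{LL,R3a,R3b}. For arbitrary submanifolds \eqref{isop} holds with a smaller constant \cite{MS,B}. When $n\ge3$, or in higher codimension, we know of no published proof of \eqref{isop} for any $p<n$ without a restriction on the shape of $\Sigma$.

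Our main result covers most of the range $1\le p<n$. We always take $m\ge2$, and regard hypersurfaces as lying in $\R^{n+2}$. Set
\begin{equation}\label{defp}
\mu_j:=\frac{\Gamma(\frac{j+1}2)\,\Gamma(\frac m2)}{2\sqrt\pi\,\Gamma(\frac{j+m}2)},\qquad
\beta:=\frac{\mu_{n-1}^{n/(n-1)}}{\mu_n},\qquad
p_{n,m}:=\frac{n}{1+(n-1)\beta}.
\end{equation}

\begin{theorem}\label{power}
Let $n,m\ge2$ and $p\ge p_{n,m}$. Then every closed $n$-dimensional submanifold of $\R^{n+m}$ satisfies \eqref{isop}, with equality only for round spheres. Moreover
\begin{equation}\label{pbounds}
1<p_{n,m}<\frac74\qquad\text{and}\qquad \frac1{p_{n,m}}\ge1+\frac{\log\mu_{n-1}}n .
\end{equation}
\end{theorem}

For fixed $m$ the number $\mu_{n-1}$ is of order $n^{-(m-1)/2}$, so $p_{n,m}\to1$ as $n\to\infty$. For hypersurfaces we have $\mu_{n-1}^2\ge\mu_{n-1}\mu_n=1/(2\pi n)$, and
\[
p_{2,2}=\frac{2\pi^2}{\pi^2+4}<1.43,\qquad p_{3,2}=\frac{24}{8+3\pi}<1.38,\qquad
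\frac1{p_{n,2}}\ge1-\frac{\log(2\pi n)}{2n}.
\]
Inequality \eqref{isop} is the case $u=1$ of a Michael--Simon inequality. In particular the constant on its left hand side cannot be increased, whatever the coefficient of the gradient term.

\begin{theorem}\label{sobolev}
Let $n,m\ge2$, $p_{n,m}\le p<n$ and $p^*=np/(n-p)$. If $\Sigma$ is any $n$-dimensional submanifold of $\R^{n+m}$ and $u\in C_c^\infty(\Sigma)$, then
\[
\omega_n^{\frac1n}\|u\|_{p^*}\le\|Hu\|_p+\frac{\mu_{n-1}}{n\mu_n}\left(\frac{p(n-1)}{n-p}\right)^{2-\frac1n}\|\nabla u\|_p .
\]
\end{theorem}

Next we turn to general integrands. After rescaling $f$ we may prescribe the area to be $\omega_n$. Put
\[
\delta_n:=(2n+2)^{-\frac{n+1}n},\qquad b_n(t):=\max\{t,\delta_n\}^{\frac1{n+1}}.
\]

\begin{theorem}\label{general}
Let $n\ge2$, and let $f:[0,\infty)\to\R$ be continuous and differentiable at $1$.
\begin{enumerate}
\item If $f'(1)>0$ and
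\[
f(t)\ge f(1)+\tfrac{n+1}n f'(1)\,(t-b_n(t))\qquad\text{for all }t\ge0,
\]
then unit spheres are the only minimizers of $E_f$ among closed $n$-dimensional submanifolds of $\R^{n+3}$ with area $\omega_n$.
\item If $\Sp^n$ minimizes $E_f$ among closed embedded hypersurfaces of $\R^{n+1}$ with area $\omega_n$, then
\[
f(t)\ge f(1)+f'(1)\,(t-1)\qquad\text{for all }t\ge0.
\]
\end{enumerate}
\end{theorem}

Part (1) allows nonconvex integrands and integrands of linear growth. For instance it gives the sharp bound $\int_\Sigma H\ge\int_\Sigma b_n(H)$ when $|\Sigma|=\omega_n$.

\begin{remark}
We do not settle the range $1\le p<p_{n,m}$, and we do not claim that \eqref{isop} fails there. In particular Minkowski's inequality for arbitrary hypersurfaces of dimension $n\ge3$ is not proved here. It corresponds to replacing $b_n$ by its limit $1$ in the last bound.
\end{remark}

The gap between (1) and (2) closes as $n\to\infty$, which leads to the following statement.

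\begin{corollary}\label{corollary}
Let $f\in C^2([0,\infty))$ be convex, with $f'(1)>0$ and $f''(1)>0$. Then the conclusion of Theorem \ref{general}(1) holds for all sufficiently large $n$.
\end{corollary}

Section \ref{sec_power} contains the proofs of Theorems \ref{power} and \ref{sobolev}. Unlike \cite{FKN,FKN2}, we make no reduction to convex sets. We use the Alexandrov--Bakelman--Pucci method, which Cabr\'e \cite{Ca} applied to the isoperimetric problem and Brendle \cite{B} adapted to submanifolds. The construction in Lemma \ref{abp} is Brendle's. In \cite{B} the Laplacian of the potential is an affine function of $H$ and the Jacobian is replaced by its maximum on each normal fibre, which is sharp for flat discs. Here the Jacobian is averaged over the fibre, and the Laplacian is the nonlinear function of $H$ which is optimal for this average. The resulting estimate is sharp for spheres. A Sturm-type argument then compares it with a power of $H$. Theorem \ref{general} and Corollary \ref{corollary} are proved in Section \ref{sec_general}.

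Submanifolds are smooth, connected and immersed, and have no boundary unless we say otherwise. We denote the second fundamental form by $A$ and the mean curvature vector by ${\bf H}=\frac1n\operatorname{tr}A$, so that $H=|{\bf H}|$. We write $Z$ for the first coordinate of a uniformly distributed point of $\Sp^{m-1}$, and $\E$ for the mean value. The density of $Z$ on $(-1,1)$ is proportional to $(1-Z^2)^{(m-3)/2}$. For $a\in\R$ and $h\ge0$ let
\[
\Psi_j(a,h):=\E\,(a+hZ)_+^j,
\]
where $s_+^0$ stands for the indicator of $s>0$. The usual formulas for Beta integrals and for areas of spheres give
\begin{equation}\label{moments}
\Psi_j(0,1)=\mu_j,\qquad |\Sp^{n+m-1}|=|\Sp^{m-1}|\,\omega_n\,\mu_n .
\end{equation}

\section{Proof of Theorems \ref{power} and \ref{sobolev}}\label{sec_power}
The proofs rest on three lemmas. All the geometry is in the first one.

\begin{lemma}\label{abp}
Let $\Sigma$ be a compact $n$-dimensional submanifold of $\R^{n+m}$, possibly with boundary. Let $\rho>0$ be smooth and $a$ be Lipschitz on $\Sigma$, with
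\begin{equation}\label{compat}
n\int_\Sigma\rho\, a\ge\int_\Sigma|\nabla\rho|+\int_{\partial\Sigma}\rho .
\end{equation}
Then
\begin{equation}\label{abpineq}
\int_\Sigma\Psi_n(a,H)\ge\mu_n\,\omega_n .
\end{equation}
If $m\ge3$, $\Sigma$ is closed, $\rho=1$ and $\Psi_n(a,H)>0$ everywhere, then the inequality is strict unless $a\equiv0$.
\end{lemma}
\begin{proof}
Since $\Psi_n$ is nondecreasing in $a$, we may subtract a nonnegative constant from $a$ and assume equality in \eqref{compat}. Then the Neumann problem
\[
\operatorname{div}(\rho\nabla\phi)=n\rho\,a-|\nabla\rho|\quad\text{in }\Sigma,\qquad \partial_\eta\phi=1\quad\text{on }\partial\Sigma,
\]
where $\eta$ is the outer conormal, has a solution $\phi\in C^2(\Sigma)$. At points where $|\nabla\phi|<1$ the equation gives $\Delta\phi\le na$.

On the normal bundle consider the map $\Theta(x,y)=\nabla\phi(x)+y$. Its differential is block triangular with respect to the tangent and normal spaces, and its Jacobian is the determinant of
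\[
B(x,y):=D^2\phi(x)-\langle A(x),y\rangle .
\]
Let $\mathcal C$ be the set of pairs $(x,y)$ with $x\notin\partial\Sigma$, $|\nabla\phi(x)|^2+|y|^2<1$ and $B(x,y)\ge0$. On $\mathcal C$ the inequality of arithmetic and geometric means yields
\begin{equation}\label{jac}
0\le\det B(x,y)\le\bigl(a(x)-\langle{\bf H}(x),y\rangle\bigr)_+^n .
\end{equation}
If $\xi\in\R^{n+m}$ and $|\xi|<1$, the function $\phi(x)-\langle\xi,x\rangle$ has positive conormal derivative on $\partial\Sigma$. Hence it attains its minimum at an interior point $x$. There $\xi=\nabla\phi(x)+y$ with $y$ normal, and $B(x,y)\ge0$. Thus $\Theta(\mathcal C)$ is the open unit ball.

Let $0<\eps<1$, and let $Y_x$ be the set of normal vectors $y$ at $x$ such that $1-\eps<|\nabla\phi(x)|^2+|y|^2<1$. By the area formula and \eqref{jac},
\[
\frac{|\Sp^{n+m-1}|}{n+m}\Bigl(1-(1-\eps)^{\frac{n+m}2}\Bigr)\le\int_{\{|\nabla\phi|<1\}}\int_{Y_x}\bigl(a-\langle{\bf H},y\rangle\bigr)_+^n\,dy\,dx .
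\]
The mean of the integrand over a sphere $|y|=r\le1$ is $\E(a+rHZ)_+^n$. This is an even convex function of $r$, so it is at most $\Psi_n(a,H)$. Since $m\ge2$, the volume of $Y_x$ is at most $\frac\eps2|\Sp^{m-1}|(1-|\nabla\phi|^2)^{(m-2)/2}$. Dividing by $\eps$, letting $\eps\to0$ and using \eqref{moments}, we get
\begin{equation}\label{weighted}
\mu_n\,\omega_n\le\int_{\{|\nabla\phi|<1\}}(1-|\nabla\phi|^2)^{\frac{m-2}2}\,\Psi_n(a,H),
\end{equation}
and \eqref{abpineq} follows.

Under the additional assumptions, subtracting a positive constant from $a$ strictly decreases $\Psi_n(a,H)$. If nothing was subtracted and $a\not\equiv0$, then $\phi$ is not constant, and the weight in \eqref{weighted} is less than $1$ on a nonempty open set. In both cases \eqref{abpineq} is strict.
\end{proof}

\begin{lemma}\label{exponent}
The exponent $p_{n,m}$ satisfies \eqref{pbounds}.
\end{lemma}
\begin{proof}
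Put $k=n-1$, so that $n/p_{n,m}=1+k\beta$. H\"older's inequality gives $\beta<1$, hence $p_{n,m}>1$. Since $\mu_{k+1}\le\mu_k$, we have $\beta\ge\mu_k^{1/k}\ge1+\frac1k\log\mu_k$, which is the last inequality in \eqref{pbounds}.

It remains to show that $p_{n,m}<7/4$. A standard Gaussian variable can be written as $G=RZ$ with $R>0$ independent of $Z$. Its moments $g_j=\E\, G_+^j$ equal $\mu_j\,\E R^j$, and $(\E R^k)^{1+1/k}\le\E R^{k+1}$. Moreover $g_{k+2}=(k+1)g_k$, so $g_{k+1}\le\sqrt{k+1}\,g_k$ by the Cauchy--Schwarz inequality. Therefore
\[
\beta\ge\frac{g_k^{1+1/k}}{g_{k+1}}\ge\frac{g_k^{1/k}}{\sqrt{k+1}}.
\]
We have $g_k\ge e^{-1/2}(k/e)^{k/2}$. Indeed this holds for $g_1=(2\pi)^{-1/2}$ and $g_2=1/2$, and it passes from $k$ to $k+2$ because $\frac12\int_k^{k+2}\log x\,dx\le\log(k+1)$. Using $e^{-5/6}>3/7$ we obtain
\[
\beta\ge e^{-\frac12-\frac1k}\ge e^{-\frac56}\left(\frac43-\frac1k\right)>\frac47-\frac3{7k},
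\]
that is $1+k\beta>\frac47n$.
\end{proof}

We now choose the function $a$. For $h\ge0$ let
\begin{equation}\label{defPhi}
\Phi(h):=\frac1{\mu_n}\min_{a\in\R}\bigl\{\Psi_n(a,h)-n\mu_{n-1}a\bigr\}.
\end{equation}
The function $\Psi_n$ is $C^1$ and convex, with $\partial_a\Psi_n=n\Psi_{n-1}$. So the minimum is attained only at the point $a=\alpha(h)$ determined by
\begin{equation}\label{defalpha}
\Psi_{n-1}(\alpha(h),h)=\mu_{n-1}.
\end{equation}
Since $|Z|\le1$, the function $\alpha$ is $1$-Lipschitz. It satisfies $\alpha(0)=\mu_{n-1}^{1/(n-1)}$, $\alpha(1)=0$ and $\alpha(h)/h\to-1$ as $h\to\infty$. As the minimizer depends continuously on $h$, the function $\Phi$ is $C^1$ and
\begin{equation}\label{dPhi}
\Phi'(h)=\frac n{\mu_n}\,\E\bigl[Z(\alpha(h)+hZ)_+^{n-1}\bigr].
\end{equation}
In particular
\begin{equation}\label{values}
\Phi(1)=1,\qquad\Phi'(1)=n,\qquad\Phi(0)=-(n-1)\beta=1-\frac n{p_{n,m}}.
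\end{equation}

\begin{lemma}\label{compare}
If $p\ge p_{n,m}$, then
\[
\Phi(h)\le1+\frac np\,(h^p-1)\qquad\text{for all }h\ge0,
\]
and the inequality is strict for $h\notin\{0,1\}$.
\end{lemma}
\begin{proof}
The right hand side is nondecreasing in $p$, so we take $p=p_{n,m}$. By Lemma \ref{exponent}, $0<p-1<1$. Again $k=n-1$.
\vskip.2cm

\noindent{\sc Step 1.} The logarithmic derivative of $\Phi'$.
\vskip.1cm

\noindent For $t>-1$ let $\psi_j(t)=\Psi_j(t,1)>0$ and
\[
v(t):=\frac{\E[Z(t+Z)_+^k]}{\psi_k(t)},\qquad z(t):=\frac{\E[Z(t+Z)_+^{k-1}]}{\psi_{k-1}(t)}.
\]
Then $t+v=\psi_{k+1}/\psi_k$ and $t+z=\psi_k/\psi_{k-1}$. Both functions are continuous, and smooth for $t\ne1$. We have $v>0$ by the symmetry of $Z$, and $v>z$ by the Cauchy--Schwarz inequality. From $\psi_j'=j\psi_{j-1}$ we get
\begin{equation}\label{dv}
v'=-\frac{\ell\, v}{t+z}<0,\qquad\text{where}\quad \ell:=k\left(1-\frac zv\right).
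\end{equation}
Set $t=\alpha(h)/h$. Then \eqref{defalpha} reads $h^k\psi_k(t)=\mu_k$. Hence $t\mapsto h$ is a decreasing bijection of $(-1,\infty)$ onto $(0,\infty)$, with $d\log h/dt=-1/(t+z)$. By \eqref{dPhi}, $\Phi'(h)=n\mu_kv(t)/\mu_n$, and so
\begin{equation}\label{elast}
\frac{d\log\Phi'}{d\log h}=\ell(t).
\end{equation}
Since $-t\le z<v\le1$, we have $\ell\to0$ as $t\to-1$. As $t\to\infty$ we have $tv\to k\,\E Z^2$ and $tz\to(k-1)\E Z^2$, so $\ell\to1$.
\vskip.2cm

\noindent{\sc Step 2.} Let $0<q<1$. Then $\ell$ is not identically $q$ on any interval, and there are no points $t_1<t_2$ with $\ell(t_1)>q>\ell(t_2)$.
\vskip.1cm

\noindent Integration by parts gives $(m-1)\E[ZF(Z)]=\E[(1-Z^2)F'(Z)]$ for Lipschitz $F$. We take $F(Z)=(t+Z)_+^k$ and write $1-Z^2=1+tZ-Z(t+Z)$. With $\lambda=(m+k-1)/k$ this yields $\lambda v(t+z)=1+tz$, or
\begin{equation}\label{relation}
(\lambda v-t)(t+z)=1-t^2 .
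\end{equation}
Let $c=1-q/k>0$ and $w=z-cv=\frac vk(q-\ell)$. Substituting $z=cv+w$ in \eqref{relation} we find
\begin{equation}\label{wrel}
(\lambda v-t)\,w=1-(\lambda-c)\,tv-\lambda cv^2 .
\end{equation}
Consider a zero $t\ne1$ of $w$. There $z=cv$, and $(t+cv)v'=-qv$ by \eqref{dv}. We differentiate \eqref{wrel}, multiply by $t+cv$ and use \eqref{relation}:
\[
(1-t^2)\,w'=-(\lambda-c)(tv+cv^2)+q\bigl((\lambda-c)\,tv+2\lambda cv^2\bigr).
\]
At the same point \eqref{wrel} gives $(\lambda-c)tv=1-\lambda cv^2$. Thus at every zero $t\ne1$ of $w$
\begin{equation}\label{sturm}
(1-t^2)\,w'(t)=S(t):=c\,(c+q\lambda)\,v(t)^2-(1-q).
\end{equation}
By \eqref{dv} the function $S$ is strictly decreasing. In particular $w$ cannot vanish on an interval.

Suppose now that $\ell(t_1)>q>\ell(t_2)$ with $t_1<t_2$. Changing $q$ slightly we may assume $q\ne\ell(1)$, so that $w(1)\neq0$. The function $w$ is positive near $-1$, negative at $t_1$, positive at $t_2$ and negative near $\infty$. So it has zeros $s_1<s_2<s_3$ with
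\[
w'(s_1)\le0,\qquad w'(s_2)\ge0,\qquad w'(s_3)\le0 .
\]
If $s_2<1$, then \eqref{sturm} gives $S(s_1)\le0\le S(s_2)$. If $s_2>1$, it gives $S(s_2)\le0\le S(s_3)$. Both contradict the strict decrease of $S$.
\vskip.2cm

\noindent{\sc Step 3.} Conclusion.
\vskip.1cm

\noindent Apply Step 2 with $q=p-1$. By \eqref{elast} and the limits of $\ell$, the ratio $Q(h)=\Phi'(h)/(nh^{p-1})$ is first strictly increasing and then strictly decreasing on $(0,\infty)$. The difference $D(h)=1+\frac np(h^p-1)-\Phi(h)$ has derivative $nh^{p-1}(1-Q)$. By \eqref{values}, $D(0)=D(1)=0$ and $Q(1)=1$. Rolle's theorem provides $h_1\in(0,1)$ with $Q(h_1)=1$. Hence $Q>1$ on $(h_1,1)$, and $Q<1$ on $(0,h_1)$ and on $(1,\infty)$. So $D$ strictly increases on $(0,h_1)$, strictly decreases on $(h_1,1)$ and strictly increases on $(1,\infty)$. It is therefore positive except at $0$ and $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sobolev}]
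Assume first that $\Sigma$ is compact, possibly with boundary, and that $u$ is smooth and positive. Put
\[
s=\frac{p(n-1)}{n-p},\qquad U=u^{\frac p{n-p}},\qquad\rho=U^{n-1}=u^s,\qquad a=U\,\alpha(H/U),
\]
and
\[
N=\int_\Sigma U^n=\int_\Sigma u^{p^*},\qquad T=\int_\Sigma|\nabla\rho|+\int_{\partial\Sigma}\rho .
\]
After multiplying $u$ by a positive constant we can arrange equality in \eqref{compat}. Indeed, with $\tau U$ in place of $U$, equality means
\[
n\int_\Sigma\tau U^n\,\alpha\Bigl(\frac H{\tau U}\Bigr)-T=0 .
\]
The left hand side is continuous in $\tau$ and tends to $+\infty$ as $\tau\to\infty$. As $\tau\to0$ it tends to $-n\int_\Sigma H\rho-T$. This limit is negative, because $T>0$ if $\Sigma$ has a boundary and $H\not\equiv0$ if it does not.

By homogeneity and \eqref{defPhi},
\[
\Psi_n(a,H)=\mu_n\,U^n\,\Phi(H/U)+n\mu_{n-1}\,\rho\,a .
\]
Thus Lemmas \ref{abp} and \ref{compare} give
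\begin{equation}\label{key}
\omega_n-\frac{\mu_{n-1}}{\mu_n}\,T\le\int_\Sigma U^n\,\Phi(H/U)\le\frac np\,\|Hu\|_p^p-\Bigl(\frac np-1\Bigr)N .
\end{equation}
In terms of $L=\omega_n+(\frac np-1)N$ this says $L\le\frac np\|Hu\|_p^p+\frac{\mu_{n-1}}{\mu_n}T$. The weighted inequality of arithmetic and geometric means, used in two ways, yields
\begin{equation}\label{young}
L\ge\frac np\,\omega_n^{\frac pn}N^{1-\frac pn},\qquad L\ge n\,\omega_n^{\frac1n}\Bigl(\frac Ns\Bigr)^{1-\frac1n}.
\end{equation}
Dividing by $L$ we obtain $1\le X^p+Y$, where
\[
X=\frac{\|Hu\|_p}{\omega_n^{1/n}\|u\|_{p^*}},\qquad
Y=\frac{\mu_{n-1}}{n\mu_n}\,\frac{s^{1-\frac1n}\,T}{\omega_n^{1/n}N^{1-\frac1n}}.
\]
Since $X^p\le X$ when $X\le1$, it follows that $1\le X+Y$. By H\"older's inequality $\int_\Sigma|\nabla\rho|\le sN^{1-1/p}\|\nabla u\|_p$. Hence
\begin{equation}\label{withbdry}
\omega_n^{\frac1n}\|u\|_{p^*}\le\|Hu\|_p+\frac{\mu_{n-1}}{n\mu_n}\,s^{1-\frac1n}\left(s\|\nabla u\|_p+N^{\frac1p-1}\int_{\partial\Sigma}u^s\right).
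\end{equation}
This inequality is homogeneous in $u$, so it holds without our normalization.

For general $\Sigma$ and $0\not\equiv u\in C_c^\infty(\Sigma)$, choose a compact connected smooth domain of $\Sigma$ whose interior contains the support of $u$. Apply \eqref{withbdry} there to $\sqrt{u^2+\eps^2}$ and let $\eps\to0$. The boundary term tends to zero, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{power}]
The bounds \eqref{pbounds} were proved in Lemma \ref{exponent}. We can write \eqref{isop} as
\[
\left(\frac1{|\Sigma|}\int_\Sigma H^p\right)^{\frac1p}\ge\left(\frac{\omega_n}{|\Sigma|}\right)^{\frac1n}.
\]
The left hand side is nondecreasing in $p$. So for both the inequality and its equality case it suffices to consider $p=p_{n,m}<n$. The inequality is then Theorem \ref{sobolev} with constant $u$.

For constant $u$ we have $T=0$ in the preceding proof. If equality holds in \eqref{isop}, it must hold throughout \eqref{key} and in the first inequality of \eqref{young}. The latter means $U^n|\Sigma|=\omega_n$. The former implies, by Lemma \ref{compare}, that $H$ takes only the values $0$ and $U$. As $H$ is continuous and $H\not\equiv0$, we get $H\equiv U$. Thus $\int_\Sigma H^n=\omega_n$, and $\Sigma$ is a round sphere by \eqref{chen}.
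\end{proof}

\section{Proof of Theorem \ref{general} and Corollary \ref{corollary}}\label{sec_general}

\begin{proof}[Proof of Theorem \ref{general}]
(1) Let $|\Sigma|=\omega_n$. By assumption
\[
E_f(\Sigma)\ge E_f(\Sp^n)+\tfrac{n+1}n f'(1)\int_\Sigma\bigl(H-b_n(H)\bigr).
\]
So we have to show that the last integral is positive unless $\Sigma$ is a unit sphere.

Suppose that $a=b_n(H)-H$ satisfies $\int_\Sigma a\ge0$. We use Lemma \ref{abp} with $m=3$ and $\rho=1$. In this case $Z$ is uniformly distributed on $[-1,1]$ and $\mu_n=1/(2n+2)$. Where $H\ge\delta_n$ we have
\[
\Psi_n(a,H)=\mu_n\,\frac{(a+H)^{n+1}-(a-H)_+^{n+1}}H\le\mu_n\,\frac{b_n(H)^{n+1}}H=\mu_n ,
\]
and where $H<\delta_n$ we have
\[
\Psi_n(a,H)\le(a+H)^n=\delta_n^{\frac n{n+1}}=\mu_n .
\]
Hence equality holds in \eqref{abpineq}. Since $a+H>0$, the function $\Psi_n(a,H)$ is positive, and the lemma gives $a\equiv0$. The only fixed point of $b_n$ is $1$, so $H\equiv1$. By \eqref{chen}, $\Sigma$ is a unit sphere.
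\vskip.2cm

\noindent(2) We test with corrugated spheres. Let $\zeta$ be a smooth $1$-periodic function with mean zero, and let $\vartheta$ be periodic with $\vartheta''=-\zeta$. Let $\chi:[-1,1]\to[0,1]$ be smooth and vanish near $\pm1$. Consider the radial graphs $\{(1+r_j(x))x:\ x\in\Sp^n\}$, where
\[
r_j(x)=\frac{n\,\chi(x_1)\,\vartheta(jx_1)}{j^2\,(1-x_1^2)}.
\]
The functions $r_j$ are bounded in $C^2$ and tend to $0$ in $C^1$. Since $|\nabla x_1|^2=1-x_1^2$ on $\Sp^n$, the graphs have
\[
H=\bigl|1-\tfrac1n\Delta r_j\bigr|+o(1)=|1+\chi(x_1)\zeta(jx_1)|+o(1)
\]
uniformly as $j\to\infty$. We dilate them, by factors tending to $1$, so that their area is $\omega_n$. In the limit the minimality of $\Sp^n$ gives
\[
\int_{\Sp^n}\int_0^1f\bigl(|1+\chi(x_1)\zeta(\sigma)|\bigr)\,d\sigma\,dx\ge\omega_nf(1).
\]
Let $\chi\to1$ on $(-1,1)$, and let $\zeta$ converge boundedly and a.e.\ to a step function with two values. For $t\ge0$ and small $\theta>0$ we obtain
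\[
\theta f(t)+(1-\theta)f\Bigl(1-\frac{\theta(t-1)}{1-\theta}\Bigr)\ge f(1).
\]
Differentiating at $\theta=0$ proves the claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary}]
Let $d(t)=\min\{|t-1|,|t-1|^2\}$. By convexity and $f''(1)>0$ there is $c>0$ such that
\[
f(t)\ge f(1)+f'(1)(t-1)+c\,d(t)\qquad\text{for all }t\ge0 .
\]
On the other hand $b_n(t)\ge1+\frac1{n+1}\log\max\{t,\delta_n\}$, so that
\[
\frac{n+1}n\bigl(t-b_n(t)\bigr)-(t-1)\le\frac{t-1-\log\max\{t,\delta_n\}}n\le\frac{4\log(1/\delta_n)}n\,d(t).
\]
In the last step we used $t-1-\log t\le2d(t)$ for $t\ge1/2$, and $4d(t)\ge1$ for $t\le1/2$. Since $n^{-1}\log(1/\delta_n)\to0$, the hypothesis of Theorem \ref{general}(1) is satisfied for all large $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFM} V. Agostiniani, M. Fogagnolo, L. Mazzieri, \emph{Minkowski inequalities via nonlinear potential theory}, Arch. Ration. Mech. Anal. 244 (2022), 51--85.

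\bibitem{B} S. Brendle, \emph{The isoperimetric inequality for a minimal submanifold in Euclidean space}, J. Amer. Math. Soc. 34 (2021), 595--603.

\bibitem{BH} D. Bucur, A. Henrot, \emph{A new isoperimetric inequality for elasticae}, J. Eur. Math. Soc. 19 (2017), 3355--3376.

\bibitem{Ca} X. Cabr\'e, \emph{Isoperimetric, Sobolev, and eigenvalue inequalities via the Alexandroff--Bakelman--Pucci method: a survey}, arXiv:1507.04563.

\bibitem{Ch} B.-Y. Chen, \emph{On the total curvature of immersed manifolds, I: An inequality of Fenchel--Borsuk--Willmore}, Amer. J. Math. 93 (1971), 148--162.

\bibitem{DHMT} J. Dalphin, A. Henrot, S. Masnou, T. Takahashi, \emph{On the minimization of total mean curvature}, J. Geom. Anal. 26 (2016), 2729--2750.

\bibitem{FKN} V. Ferone, B. Kawohl, C. Nitsch, \emph{The elastica problem under area constraint}, Math. Ann. 365 (2016), 987--1015.

\bibitem{FKN2} V. Ferone, B. Kawohl, C. Nitsch, \emph{Generalized elastica problems under area constraint}, arXiv:1606.01569.

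\bibitem{FNT} V. Ferone, C. Nitsch, C. Trombetti, \emph{On the maximal mean curvature of a smooth surface}, arXiv:1604.06042.

\bibitem{GL} P. Guan, J. Li, \emph{The quermassintegral inequalities for $k$-convex starshaped domains}, Adv. Math. 221 (2009), 1725--1732.

\bibitem{LL} J. Li, X. Li, \emph{Minkowski inequality for surfaces}, arXiv:2612.06212.

\bibitem{MS} J. H. Michael, L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem{R3a} \emph{A sharp total mean curvature inequality in $\R^3$}, preprint, arXiv:2612.06586.

\bibitem{R3b} \emph{Mean width and the Minkowski inequality for closed embedded surfaces}, preprint, arXiv:2612.11337.

\end{thebibliography}

\end{document}
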